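\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\title{The information operator and the Bernstein--von Mises theorem\\ for discretely observed non-reversible and subelliptic diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a diffusion on a closed manifold, driven by bracket-generating vector fields and observed at times $0,\Delta,\dots,n\Delta$ with $\Delta>0$ fixed. The drift and the diffusion matrix are unknown functions, and neither reversibility nor ellipticity is assumed. We show that, up to a finite-dimensional kernel, the LAN norm is equivalent to an explicit Sobolev norm of negative order and the Fisher information operator is a bijection of the smooth functions. The kernel vanishes for all $\Delta$ outside a discrete set. If the vector fields are equiregular and no horizontal vector field commutes with the generator, the coefficients are identified at every lag, and for a known diffusion matrix the kernel also vanishes at every lag. On contact manifolds these two conditions always hold. We deduce a nonparametric Bernstein--von Mises theorem with efficient covariance. The main tools are subelliptic estimates, a Korn inequality for H\"ormander vector fields, and trace inequalities for the transition semigroup.
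\end{abstract}

\section{Introduction}

Let $(X_t:t\ge0)$ be a diffusion process on the torus $\T^d$ solving
\begin{equation}\label{eq:sde}
dX_t=b(X_t)\,dt+\sqrt2\,dB_t,
\end{equation}
with $B$ a Brownian motion, and suppose that the vector field $b$ is unknown. In the \emph{low frequency} scheme one has to infer $b$ from
\[
X^{(n)}=(X_0,X_\Delta,\dots,X_{n\Delta}),
\]
where the lag $\Delta>0$ stays fixed as $n\to\infty$. We study this problem in a setting that also allows for an unknown diffusion matrix and for noise that acts only in some directions; see Section~\ref{sec:model}.

For scalar diffusions, Gobet, Hoffmann and Rei\ss{} \cite{GHR} found the minimax rates, and Nickl and S\"ohl \cite{NS} showed that posterior distributions attain them. In several dimensions, Nickl \cite{N24} proved consistency for the scalar diffusivity of a reversible model. Convergence rates are studied there and in \cite{ABJN}, and algorithms in \cite{GiW}. All of these papers use the self-adjointness of the generator. Without it even identifiability can fail, which is the aliasing problem of econometrics \cite{Phi,HS}.

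Rates of convergence do not say whether a procedure is efficient, or whether credible sets are confidence sets. For this one needs a Bernstein--von Mises (BvM) theorem \cite{CN}. Nickl and Ray \cite{NR} proved one for \eqref{eq:sde} when the whole path is observed. At low frequency, Wang \cite{W} established local asymptotic normality (LAN) for a scalar reflected diffusion and computed the score operator $A$. He left open the next step, which is to find the range and the mapping properties of the information operator $I=A^*A$ and to deduce efficiency bounds and a BvM theorem. The answer depends on the model. The information operator has been inverted in some PDE regression problems \cite{MNP,N24b,KN}, while in others there are smooth linear functionals that have no efficient estimator \cite{NP}.

This paper carries out that step on closed manifolds, in every dimension, for non-reversible diffusions that may be degenerate. We know of no earlier description of the range of $I$, and no earlier BvM theorem, for such processes at a fixed lag. For the model \eqref{eq:sde} with a smooth drift our results read as follows.
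\begin{itemize}
\item For every $b$ and every $\Delta$, the operator $I$ is a bijection of $C^\infty(\T^d,\R^d)$, and
\[
\|h\|_{LAN}\simeq\|h\|_{H^{-2}}+\|\dv h\|_{H^{-2}} .
\]
\item The BvM theorem holds at every lag, with covariance $I^{-1}$, unless $b$ is constant along some direction. In that case $b$ is not identifiable.
\end{itemize}
Theorems \ref{thm:info}--\ref{thm:bvm} give the general statements.

The main difficulty is that there is no orthonormal eigenbasis to expand in and, in the degenerate case, no elliptic symbol to invert. We show instead that the score is a pair of resolvents up to smoothing terms, and reduce the equation $Ih=\psi$ to a differential equation of order six for a Lagrange multiplier. That equation is coercive by a Korn inequality, and regularity follows from Kohn's commutator method \cite{Kohn}. Writing the information operator as an invertible operator plus a compact one is a strategy used in \cite{N24b,KN}. For identifiability we start, as Hansen and Scheinkman \cite{HS} do, from the fact that the generator commutes with the transition operator, and combine it with the Golden--Thompson inequality.

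We do not treat reflecting boundaries, or kinetic models in which the drift is needed to generate the brackets. We also make no attempt to minimise the smoothness assumptions.

Section \ref{sec:main} states the results and derives the BvM theorem from the other two. Section \ref{sec:info} proves Theorem \ref{thm:info}. Section \ref{sec:spec} contains the estimates for the semigroup that are used throughout, and the proof of Theorem \ref{thm:id}.

\section{Main results}\label{sec:main}

\subsection{A subelliptic diffusion model}\label{sec:model}

Let $M$ be a compact connected Riemannian manifold without boundary, of dimension $d$, with volume $dx$. We write $\langle\cdot,\cdot\rangle$ for the pairing of $L^2(dx)$ and $\dagger$ for the formal adjoint. Let $\Lambda^2$ be the identity plus the non-negative Laplace--Beltrami operator, and $\|f\|_{H^s}=\|\Lambda^sf\|_{L^2}$. Scalar operators and norms are applied componentwise to vectors and matrices.

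Fix smooth vector fields $V_1,\dots,V_m$ that are linearly independent at each point and whose brackets of length at most $r$ span every tangent space. Put
\[
\nabla f=(V_1f,\dots,V_mf),\qquad \dv v=-\sum_iV_i^\dagger v_i .
\]
Vector fields of the form $v\cdot\nabla$ are called \emph{horizontal}. The frame is \emph{equiregular} if, for each $j$, the brackets of length at most $j$ span a space of constant dimension. Equiregular examples are:
\begin{itemize}
\item the torus with $V_i=\partial_i$, and any other elliptic frame ($m=d$);
\item left-invariant fields that generate the Lie algebra of a compact group;
\item $M=\T^2\times S^1$ with $V_1=\cos\vartheta\,\partial_1+\sin\vartheta\,\partial_2$ and $V_2=\partial_\vartheta$, a particle that can only move along its heading and turn.
\end{itemize}

A \emph{parameter} is a pair $\theta=(a,b)$ of functions on $M$, where $a$ takes values in the symmetric positive definite $m\times m$ matrices and $b$ in $\R^m$. We require $\theta\in H^\nu$, with $\nu$ from Lemma \ref{lem:forward}. The process $(X_t)$ is the diffusion with generator
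\[
L_\theta f=\dv(a\nabla f)+b\cdot\nabla f .
\]
Its semigroup is $P_{t,\theta}$, its transition densities are $p_{t,\theta}(x,y)$, and $p_\theta=p_{\Delta,\theta}$. We often drop the index $\theta$.

For smooth $\theta$ and $t>0$, the density $p_t$ is smooth \cite{Hor} and strictly positive \cite{Bony}. By Doeblin's theorem the sampled chain is then uniformly ergodic, with a smooth positive invariant density $\mu$. We assume $X_0\sim\mu$, write $\pi(dx,dy)=\mu(x)p_\Delta(x,y)\,dx\,dy$, and use the log-likelihood given $X_0$,
\[
\ell_n(\theta)=\sum_{i=1}^n\log p_\theta(X_{(i-1)\Delta},X_{i\Delta}).
\]

In the \emph{full model} both $a$ and $b$ are unknown. The space $\V$ of directions then consists of all smooth pairs $h=(u,v)$, with $u$ a symmetric matrix and $v$ a vector. In the \emph{drift model} $a$ is smooth and known, we identify $\theta$ with $b$, and $\V$ consists of the pairs with $u=0$. Statements refer to both models unless we say otherwise.

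\subsection{The information operator}

Fix a smooth $\theta$ and let $L_hf=\dv(u\nabla f)+v\cdot\nabla f$. By Lemma \ref{lem:forward}, the derivative of $p_\theta$ in direction $h$ is the kernel $\dot p_h$ of
\begin{equation}\label{eq:duhamel}
\dot P_h=\int_0^\Delta P_tL_hP_{\Delta-t}\,dt .
\end{equation}
The score operator, the LAN inner product and the information operator are defined by
\[
Ah=\dot p_h/p_\theta,\qquad \langle Ih,h'\rangle=\langle h,h'\rangle_{LAN}=\langle Ah,Ah'\rangle_{L^2(\pi)} .
\]
Let $N=\{h\in\V:Ah=0\}$, and let $N^\perp$ be its orthogonal complement in $L^2$.

For a word $J=(j_1,\dots,j_k)$ put $V_J=V_{j_1}\cdots V_{j_k}$. For an integer $k\ge0$, the Folland--Stein space $W^k$ has norm $(\sum_{|J|\le k}\|V_Jf\|_{L^2}^2)^{1/2}$, and $W^{-k}$ is its dual. If $m=d$ then $W^k=H^k$. Set $\dv h=(\dv u,\dv v)$, taking the divergence of $u$ row by row. Let $\X$ be the completion of $\V$, inside $W^{-2}$, for the norm
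\[
\|h\|_\X^2=\|h\|_{W^{-2}}^2+\|\dv h\|_{W^{-2}}^2 .
\]

\begin{thm}[Information operator]\label{thm:info}
Let $\theta$ be smooth and $\Delta>0$. Then $N$ has finite dimension, and the following hold.
\begin{enumerate}
\item There is $C<\infty$ such that $C^{-1}\|h\|_\X\le\|h\|_{LAN}\le C\|h\|_\X$ for all $h\in\V\cap N^\perp$.
\item $I$ maps $\V$ into itself, with kernel $N$ and range $\V\cap N^\perp$.
\end{enumerate}
\end{thm}

With continuous observations of \eqref{eq:sde}, the LAN norm is equivalent to the $L^2$ norm \cite{NR}. So discrete sampling costs one derivative in gradient directions and two in divergence-free directions. On the circle, $\X=H^{-1}$.

\subsection{Identifiability and non-degeneracy}

Call a smooth $\theta$ \emph{asymmetric} if no non-zero smooth horizontal vector field commutes with $L_\theta$. This property does not involve $\Delta$.

\begin{thm}\label{thm:id}
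Let $\theta$ be smooth.
\begin{enumerate}
\item $N=\{0\}$ for all $\Delta$ outside a closed discrete subset of $(0,\infty)$. This subset is empty if $L_\theta$ has real spectrum, for example in the reversible case.
\item Suppose that the frame is equiregular and $\theta$ is asymmetric, and let $\Delta>0$ be arbitrary. Then no other parameter $\theta'=(a',b')$ satisfies $p_{\theta'}=p_\theta$. Moreover, $N=\{0\}$ in the drift model.
\item If $M=\T^d$, $V_i=\partial_i$ and $a$ is constant, then $N=\{0\}$ in the drift model for all $b$ and $\Delta$.
\end{enumerate}
\end{thm}

The flow of a vector field $Z$ that commutes with $L_\theta$ preserves the second order part of $L_\theta$, and hence the span of the $V_i$. If this span is a contact distribution $\ker\omega$, as in the third example above, and $Z$ is horizontal, then $d\omega(Z,V_i)=0$ for all $i$, so $Z=0$. Thus \emph{on a contact manifold every smooth parameter is asymmetric, and there is no aliasing at any lag}.

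In the elliptic case asymmetry is also necessary for identifiability. Indeed, the flow of $Z$ consists of isometries, so its closure is a torus. If $Z'$ generates a circle of period $\Delta$ in that torus, then $L_\theta+Z'$ has the same transition operator as $L_\theta$. For \eqref{eq:sde}, asymmetry means that $b$ is not constant along any direction.

We do not know whether the exceptional set in part 1 can be non-empty for an asymmetric $\theta$ in the full model.

\subsection{The Bernstein--von Mises theorem}

For $R,\kappa>0$ let
\[
\Theta=\{\theta:\ \|\theta\|_{H^\kappa}\le R,\ a\ge R^{-1}\},
\]
where the condition on $a$ is dropped in the drift model. Let $\gamma$ be the centred Gaussian measure with Cameron--Martin space $H^\alpha$, that is, a Whittle--Mat\'ern prior on each coefficient. Our prior is $\gamma$ conditioned on $\Theta$. It does not depend on $n$. The posterior is $\Pi_n(d\theta)\propto1_\Theta(\theta)e^{\ell_n(\theta)}\gamma(d\theta)$, and $\bar\theta_n$ is its mean.

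Let $\theta_0$ be the true parameter, at which $A$, $I$, $N$ and $\pi$ are now evaluated. Suppose $N=\{0\}$. By Theorem \ref{thm:info}, $\X$ is a Hilbert space for $\langle\cdot,\cdot\rangle_{LAN}$. Let $\mathcal H$ be any separable Hilbert space into which $\X$ has a Hilbert--Schmidt embedding. Since $\X\subset H^{-2}$, one can take $\mathcal H=H^{-\beta}$ with $\beta>2+d/2$. Let $\mathcal N$ be the law on $\mathcal H$ of $\sum_jg_j\Psi_j$, where $(\Psi_j)$ is a LAN-orthonormal basis of $\X$ and the $g_j$ are independent standard normal variables. Its covariance on test functions $\psi,\psi'\in\V$ is $\langle\psi,I^{-1}\psi'\rangle$.

\begin{thm}[BvM theorem]\label{thm:bvm}
There is $\kappa_0$, depending only on $M$, with the following property. Let $\kappa\ge\kappa_0$ and $\alpha\ge\kappa+4d$, and let $\theta_0$ be a smooth interior point of $\Theta\subset H^\kappa$. Assume that $N=\{0\}$ and that $p_\theta\ne p_{\theta_0}$ for all $\theta\in\Theta\setminus\{\theta_0\}$. Then, as $n\to\infty$,
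\[
\mathcal W_1\Big(\mathrm{Law}\big(\sqrt n(\theta-\bar\theta_n)\mid X^{(n)}\big),\ \mathcal N\Big)\to0\quad\text{in probability},
\]
where $\mathcal W_1$ is the Wasserstein distance on $\mathcal H$. Moreover $\sqrt n(\bar\theta_n-\theta_0)\to\mathcal N$ in law in $\mathcal H$, and for every $\psi\in\V$,
\begin{equation}\label{eq:eff}
\sqrt n\,\langle\psi,\bar\theta_n-\theta_0\rangle=\frac1{\sqrt n}\sum_{i=1}^n(AI^{-1}\psi)(X_{(i-1)\Delta},X_{i\Delta})+o_P(1).
\end{equation}
\end{thm}

By Theorem \ref{thm:id}, for an equiregular frame and an asymmetric $\theta_0$, both assumptions hold at every lag in the drift model. In the full model they hold at every lag outside a discrete set.

The expansion \eqref{eq:lan} below and the martingale central limit theorem \cite{Brown} show that the model is LAN. By the convolution theorem \cite[Section 3.11]{VW}, the least asymptotic variance of a regular estimator of $\langle\psi,\theta\rangle$ is $\langle\psi,I^{-1}\psi\rangle$, and by \eqref{eq:eff} the posterior mean attains it. The two limits in Theorem \ref{thm:bvm} agree. Hence credible intervals for these functionals, and credible balls in $\mathcal H$ around $\bar\theta_n$, have asymptotically exact coverage.

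The condition on $\mathcal H$ is optimal, because it is necessary for $\mathcal N$ to exist on $\mathcal H$. On $\T^d$ with $d\ge2$ the space $\X$ contains all divergence-free fields in $H^{-2}$, so there the range $\beta>2+d/2$ is sharp.

\subsection{Proof of the Bernstein--von Mises theorem}

We use Theorem \ref{thm:info} and Lemma \ref{lem:forward}. The plan is to compare $\Pi_n$ with the Gaussian posterior of the linearised model; see \cite{GaW} for a related comparison in a regression problem. Write
\[
h=\theta-\theta_0,\qquad p_0=p_{\theta_0},\qquad \rho=p_\theta/p_0-1,\qquad |h|=\|h\|_{H^{-d-2}} .
\]
Let $\F=H^{d+1}(M\times M)$, which is a Banach algebra of continuous functions. Take $\kappa_0=10\nu+9(d+2)$. By interpolation,
\begin{equation}\label{eq:interp}
\|h\|_{H^\nu}\lesssim|h|^{9/10},\qquad\theta\in\Theta .
\end{equation}

\emph{1. Stability.} We claim that
\begin{equation}\label{eq:stab}
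|h|\lesssim\|\rho\|_{L^2(\pi)},\qquad\theta\in\Theta .
\end{equation}
As in \cite{SU}, this follows from the linear estimate. Theorem \ref{thm:info}, Lemma \ref{lem:forward} and \eqref{eq:interp} give $\|\rho\|_{L^2(\pi)}\ge c|h|-C|h|^{9/5}$, which proves \eqref{eq:stab} for $|h|\le\delta$ and some $\delta>0$. The set $\{\theta\in\Theta:|h|\ge\delta\}$ is compact in $H^\nu$, and $\|\rho\|_{L^2(\pi)}$ is continuous and positive on it.

\emph{2. Expansion of the likelihood.} Let
\[
\G_nf=n^{-1/2}\sum_{i=1}^n\big(f(X_{(i-1)\Delta},X_{i\Delta})-\pi f\big).
\]
Since $p_{t,\theta_0}(x,y)\to\mu(y)$ uniformly and exponentially fast, $E(\G_nf)^2\lesssim\|f\|_{L^2}^2$. Summing over the Laplace eigenfunctions of $M\times M$, which has dimension $2d<2(d+1)$, gives $E\|\G_n\|_{\F^*}^2\lesssim1$. So the event $\Omega_n=\{\|\G_n\|_{\F^*}\le\log n\}$ has probability tending to one.

By Lemma \ref{lem:forward}, $\|\rho\|_\F\lesssim\|h\|_{H^\nu}$ and $\|\rho-Ah\|_\F\lesssim\|h\|_{H^\nu}^2$. Also $\pi\rho=0$. Expanding $\log(1+\rho)$ in $\F$, we obtain on $\Omega_n$, for small $\|h\|_{H^\nu}$,
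\begin{equation}\label{eq:lan}
\ell_n(\theta)-\ell_n(\theta_0)=\sqrt n\,\G_nAh-\frac n2\|h\|_{LAN}^2+O\big(\sqrt n\log n\,\|h\|_{H^\nu}^2+n\|h\|_{H^\nu}^3\big).
\end{equation}

\emph{3. Localisation.} Let $\Theta_n=\{\theta\in\Theta:|h|\le n^{-2/5}\}$. For $\theta\in\Theta$ put $g=\log(1+\rho/2)$, so that $\log(1+\rho)\le2g$. The functions $\rho\ge-1$ are bounded in $\F$. Hence $\|g\|_\F\lesssim\|\rho\|_\F$ and $g\le\rho/2-c\rho^2$. By \eqref{eq:interp} and \eqref{eq:stab}, on $\Omega_n$,
\[
\ell_n(\theta)-\ell_n(\theta_0)\le2n\,\pi g+2\sqrt n\,\G_ng\le-cn|h|^2+C\sqrt n\log n\,|h|^{9/10}.
\]
For $\theta\in\Theta\setminus\Theta_n$ and large $n$ this is at most $-c'n^{1/5}$.

For large $n$ the ball $\{\|h\|_{H^\kappa}\le n^{-1/2}\}$ lies in $\Theta$, and on it \eqref{eq:lan} is at least $-C\log n$. We have $\theta_0\in H^\alpha$ and $\alpha-\kappa\ge4d$. The Cameron--Martin theorem, Weyl's law and the small ball estimate for Gaussian series \cite[Chapter 11]{GV} bound the $\gamma$-measure of this ball from below by
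\[
c\,P\Big(\sum_jj^{-8}g_j^2\le c/n\Big)\ge\exp(-Cn^{1/7}).
\]
Consequently, on $\Omega_n$ and for large $n$,
\begin{equation}\label{eq:loc}
\Pi_n(\Theta_n^c)\le\exp(-c''n^{1/5}).
\end{equation}
On $\Theta_n$ we have $\|h\|_{H^\nu}\lesssim n^{-9/25}$, so the remainder in \eqref{eq:lan} tends to zero uniformly there.

\emph{4. The linearised posterior.} Define
\[
\tilde\Pi_n(d\theta)\propto\exp\Big(\sqrt n\,\G_nAh-\frac n2\|h\|_{LAN}^2\Big)\gamma(d\theta).
\]
The embedding $H^\alpha\subset\X$ is compact and has dense range. So $H^\alpha$ has an orthonormal basis $(e_j)$ such that $\Psi_j=e_j/\sigma_j$ is a LAN-orthonormal basis of $\X$, for some $\sigma_j>0$. Write $\theta_0=\sum_jt_je_j$ and put
\[
\xi_j=\G_nA\Psi_j,\qquad\tau_j=\frac{n\sigma_j^2}{1+n\sigma_j^2}.
\]
Since $\int\dot p_h(x,y)\,dy=0$, the summands of $\xi_j$ are stationary martingale differences, and $E\xi_j\xi_l=\delta_{jl}$. Completing the square in each coordinate shows that under $\tilde\Pi_n$, with independent standard normal $g_j$,
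\begin{align*}
h&=\sum_j\Big(\sqrt{\tau_j(1-\tau_j)}\,\xi_j+\sqrt{1-\tau_j}\,g_j-(1-\tau_j)t_j\Big)e_j,\\
\sqrt n\,h&=\sum_j\Big(\tau_j\xi_j+\sqrt{\tau_j}\,g_j-\sqrt{\tau_j(1-\tau_j)}\,t_j\Big)\Psi_j .
\end{align*}
For each $j$ we have $\tau_j\to1$, and the sums $\sum\|e_j\|_{H^\kappa}^2$, $\sum\|\Psi_j\|_{\mathcal H}^2$ and $\sum t_j^2$ are finite. Put $\Xi_n=\sum_j\xi_j\Psi_j$. Taking expectations over both the data and the $g_j$, dominated convergence gives
\begin{equation}\label{eq:lin}
E\|h\|_{H^\kappa}^2\to0,\qquad E\Big\|\sqrt n\,h-\Xi_n-\sum_jg_j\Psi_j\Big\|_{\mathcal H}^2\to0 .
\end{equation}
In particular $\int n\|h\|_{\mathcal H}^2\,d\tilde\Pi_n=O_P(1)$. This applies also to $\mathcal H=H^{-d-2}$, so $\tilde\Pi_n(\Theta_n)\to1$ in probability.

\emph{5. Conclusion.} By Step 3, the density $d\Pi_n/d\tilde\Pi_n$ is a constant times $1+o_P(1)$, uniformly on $\Theta_n$. Both measures of $\Theta_n$ tend to one, so the constant tends to one. Outside $\Theta_n$ we use \eqref{eq:loc} and the boundedness of $\Theta$ for $\Pi_n$, and the Cauchy--Schwarz inequality for $\tilde\Pi_n$. This gives
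\[
\int\big(1+\sqrt n\|h\|_{\mathcal H}\big)\,d|\Pi_n-\tilde\Pi_n|=o_P(1).
\]
Together with \eqref{eq:lin}, it follows that the posterior law of $\sqrt n\,h-\Xi_n$ converges to $\mathcal N$ in $\mathcal W_1$, in probability. Comparing means, $\sqrt n(\bar\theta_n-\theta_0)=\Xi_n+o_P(1)$ in $\mathcal H$, which proves the first assertion.

Finitely many of the $\xi_j$ are jointly asymptotically standard normal, by \cite{Brown} and the ergodic theorem. Also $E\|\sum_{j>l}\xi_j\Psi_j\|_{\mathcal H}^2=\sum_{j>l}\|\Psi_j\|_{\mathcal H}^2$ for all $n$. Hence $\Xi_n\to\mathcal N$ in law. Finally,
\[
\langle\psi,\Xi_n\rangle=\sum_j\xi_j\langle I^{-1}\psi,\Psi_j\rangle_{LAN}=\G_nAI^{-1}\psi ,
\]
and \eqref{eq:eff} follows by taking $\mathcal H=H^{-d-2}$. \qed

\section{Analysis of the information operator}\label{sec:info}

In this section $\theta$ is smooth and $L=L_\theta$. After replacing $\theta$ by $\Delta\theta$ we may assume $\Delta=1$. From Section \ref{sec:spec} we use only Lemmas \ref{lem:forward} and \ref{lem:jets}.

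\subsection{Preliminaries and notation}

We need two classical results. H\"ormander's inequality \cite{Hor,Kohn} states that $W^1\subset H^\eps$ for some $\eps>0$. The theorem of Rothschild and Stein \cite{RS} states that if $Y_1,\dots,Y_m$ is a frame of horizontal fields, $f\in L^2$ and $\sum_jY_j^2f\in W^k$ with $k\ge0$, then $f\in W^{k+2}$. Both $L$ and $L^\dagger$ are such sums of squares, up to horizontal terms of lower order.

By G\aa rding's inequality, $1-L:W^1\to W^{-1}$ is Fredholm of index zero. It is injective by regularity and the maximum principle. Regularity and duality now show that
\begin{equation}\label{eq:iso}
1-L,\ 1-L^\dagger:\ W^{k+2}\to W^k\quad\text{are isomorphisms for all }k\in\mathbb Z .
\end{equation}
Put $G=(1-L)^{-1}$. To keep track of horizontal and ordinary derivatives together, define $W^k_s=\Lambda^{-s}W^k$ for $k\in\mathbb Z$ and $s\in\R$. The dual of $W^k_s$ is $W^{-k}_{-s}$. For fixed $k$, the intersection of these spaces is $C^\infty$ and their union is the space of distributions. A \emph{horizontal operator of order $j$} is a sum of words $V_J$, $|J|\le j$, with smooth matrix coefficients.

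\begin{lem}\label{lem:spaces}
\begin{enumerate}
\item $W^k_s\subset W^{k-1}_{s+\eps}$, and the inclusion $W^k_s\subset W^k_{s'}$ is compact for $s>s'$.
\item A horizontal operator $T$ of order $j$ maps $W^k_s$ boundedly to $W^{k-j}_s$. If, for some $k$, it is an isomorphism when $s=0$, then for that $k$ it is an isomorphism for every $s$.
\end{enumerate}
\end{lem}

\begin{proof}
If $F$ is a scalar pseudodifferential operator, then $[V_i,F]$ has the same order as $F$. Hence $V_JF=\sum_{|J'|\le|J|}F_{J'}V_{J'}$ with all $F_{J'}$ of that order. So for $k\ge0$, operators of order zero are bounded on $W^k$ and operators of negative order are compact. The same identity with $F=\Lambda^\eps$, and H\"ormander's inequality, give $W^k\subset W^{k-1}_\eps$ for $k\ge1$. The other values of $k$ follow by duality. This proves part 1.

The operator $\Lambda^sV_i\Lambda^{-s}-V_i$ has order zero, so it is compact from $W^k$ to $W^{k-1}$. For a smooth function $f$, the operator $\Lambda^sf\Lambda^{-s}-f$ has order $-1$, so it is compact on $W^k$. Therefore $\Lambda^sT\Lambda^{-s}-T$ is compact from $W^k$ to $W^{k-j}$. This gives the boundedness. If $T$ is an isomorphism for $s=0$, it is thus Fredholm of index zero for all $s$. It is injective for $s>0$ and has dense range for $s<0$, so it is always an isomorphism.
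\end{proof}

In particular $G$ and $G^\dagger$ map $W^k_s$ onto $W^{k+2}_s$.

\subsection{Expansion of the score operator}

We first treat $h$ and $\dv h$ as independent variables. Let $E$ be the Euclidean space of quadruples $z=(u,v,\bar u,\bar v)$, where $u$ is a symmetric matrix, $v,\bar u\in\R^m$ and $\bar v\in\R$. In the drift model we keep only $v$ and $\bar v$. Put
\[
H_z=\sum_{i,j}u_{ij}V_iV_j+(\bar u+v)\cdot\nabla,\qquad H_z'=\sum_{i,j}u_{ij}V_iV_j+(\bar u-v)\cdot\nabla-\bar v .
\]
For the $E$-valued function $z_h=(h,\dv h)$ we have $H_{z_h}=L_h$ and $H'_{z_h}=L_h^\dagger$. Define smooth $E$-valued functions $q_t,q_t'$ by requiring, for constant $z\in E$, that
\[
z\cdot q_t(x,y)=[H_zp_t(\cdot,y)](x),\qquad z\cdot q_t'(x,y)=[H'_zp_t(x,\cdot)](y).
\]
Split the integral \eqref{eq:duhamel} at $t=1/2$ and move $L_h$ to the $y$ variable in the second half. This gives $\dot p_h=\mathcal Bz_h$, where for a smooth $E$-valued function $z$,
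\begin{equation}\label{eq:B}
\mathcal Bz(x,y)=\int_0^{1/2}P_t[z\cdot q_{1-t}(\cdot,y)](x)\,dt+\int_0^{1/2}P_t^\dagger[z\cdot q'_{1-t}(x,\cdot)](y)\,dt .
\end{equation}
With the smooth positive weight $w(x,y)=\mu(x)/p_1(x,y)$ we have $\|h\|_{LAN}^2=\iint w\,(\mathcal Bz_h)^2$.

\begin{lem}\label{lem:Q}
For smooth $z,z'$,
\[
\iint w\,\mathcal Bz\,\mathcal Bz'=\langle\mathcal Qz,z'\rangle,\qquad\mathcal Q=G^\dagger\mathcal JG+\mathcal R,
\]
where $\mathcal J$ is a smooth positive definite matrix function, and $\mathcal R:W^{-2}_s\to W^2_{s+\eps}$ is bounded for every $s$.
\end{lem}

\begin{proof}
Let $\mathcal F^1_s=C^\infty(M_y;H^s(M_x))$ and $\mathcal F^2_s=C^\infty(M_x;H^s(M_y))$. Write $q=q_1$ and $q'=q_1'$. We claim that
\begin{equation}\label{eq:Bexp}
\mathcal Bz(x,y)=q(x,y)\cdot Gz(x)+q'(x,y)\cdot Gz(y)+R_1z+R_2z,
\end{equation}
with $R_i:W^{-2}_s\to\mathcal F^i_{s+\eps}$ continuous for all $s$.

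Fix $y$, and let $U_t=e^{-t}P_t$ and $F(t)=e^tz\cdot q_{1-t}(\cdot,y)$. All derivatives of $F$ in $t\in[0,1/2]$ and in $y$ are bounded in $W^{-2}_s$ by a multiple of $\|z\|_{W^{-2}_s}$. Since $U_t=-\partial_t(U_tG)$, two integrations by parts give
\[
\int_0^{1/2}U_tF\,dt=GF(0)+G^2F'(0)-U_{1/2}\big(GF(\tfrac12)+G^2F'(\tfrac12)\big)+\int_0^{1/2}U_tG^2F''\,dt .
\]
Now $G^2$ maps $W^{-2}_s$ to $W^2_s\subset H^{s+\eps}$. By Lemma \ref{lem:forward}, the $U_t$ are uniformly bounded on $H^{s+\eps}$ and $U_{1/2}$ is smoothing. So all terms except the first can be put into $R_1z$. Next,
\[
GF(0)=q\cdot Gz+G\,[L,q]\cdot Gz .
\]
The commutator $[L,q]$ is horizontal of order one, so the last term lies in $W^1_s\subset H^{s+\eps}$. The second integral in \eqref{eq:B} is treated in the same way, with $L^\dagger$ in place of $L$. There we may replace $G^\dagger z$ by $Gz$, because $G^\dagger-G=G^\dagger(L^\dagger-L)G$ maps $W^{-2}_s$ to $W^1_s$. This proves \eqref{eq:Bexp}.

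The form $(f,f')\mapsto\iint wff'$ is continuous on $\mathcal F^i_s\times\mathcal F^i_{-s}$. It is also continuous on $\mathcal F^1_s\times\mathcal F^2_{s'}$ for all $s$ and $s'$, since in each variable one of the two factors is smooth. Insert \eqref{eq:Bexp} for $z$ and $z'$. The products of the leading terms of the same type add up to $\langle\mathcal JGz,Gz'\rangle$, where
\[
\mathcal J(x)=\int(w\,qq^{T})(x,y)\,dy+\int(w\,q'q'^{T})(y,x)\,dy .
\]
Every other product is bounded by $C_s\|z\|_{W^{-2}_s}\|z'\|_{W^{-2}_{-s-\eps}}$, which is the assertion about $\mathcal R$.

Suppose that $z\cdot\mathcal J(x)z=0$ for some $z\in E$. By Lemma \ref{lem:jets}, $H_zf(x)=H_z'f(x)=0$ for all smooth $f$. Since the $V_i(x)$ are linearly independent, this forces $u=0$, then $\bar u\pm v=0$ and $\bar v=0$. So $\mathcal J(x)$ is positive definite.
\end{proof}

\subsection{A Korn inequality}

The formal adjoint of $h\mapsto-\dv h$ acts on $\phi=(\phi_1,\dots,\phi_m,\phi_0)$ by
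\[
\mathcal E\phi=\Big(\big(\tfrac12(V_i\phi_j+V_j\phi_i)\big)_{i,j},\ \nabla\phi_0\Big).
\]
In the drift model only $\phi_0$ is present. On stratified groups the maximal hypoellipticity of this operator appears in \cite[Example 3.3]{VSY}. We give a direct proof for our vector fields, using a standard argument from the theory of integrable modules \cite[Chapter 3]{Kac}.

\begin{lem}\label{lem:korn}
For smooth $\phi$ we have $\|\phi\|_{W^3}\lesssim\|\mathcal E\phi\|_{W^2}+\|\phi\|_{W^2}$.
\end{lem}

\begin{proof}
The estimate for $\phi_0$ is trivial, so we consider $\phi_1,\dots,\phi_m$. Let $\mathfrak g$ be the free nilpotent Lie algebra of step $r$ on generators $Y_1,\dots,Y_m$, and $\mathcal U$ its enveloping algebra, graded by word length. Let $\mathcal M$ be the graded left $\mathcal U$-module with generators $e_1,\dots,e_m$ of degree zero and relations $Y_ie_j+Y_je_i=0$. We show that $\mathcal M$ has finite dimension.

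Since $Y_ie_i=0$, we have
\[
Y_i^{r+1}e_j=-Y_i^rY_je_i=-\big((\ad Y_i)^rY_j\big)e_i=0 .
\]
As $\ad Y_i$ is locally nilpotent on $\mathcal U$, it follows that $Y_i$ acts locally nilpotently on all of $\mathcal M$. So $e^{tY_i}$ is defined on $\mathcal M$, and conjugation by it sends the action of $Y\in\mathfrak g$ to that of $e^{t\ad Y_i}Y$. Hence the span of the elements of $\mathfrak g$ that act locally nilpotently is invariant under each $\ad Y_i$. It contains the generators, so it equals $\mathfrak g$. Choose a basis of $\mathfrak g$ consisting of such elements. By the Poincar\'e--Birkhoff--Witt theorem, $\mathcal M$ is spanned by the ordered monomials in this basis applied to the $e_j$. Applying the factors one at a time, we see that this span has finite dimension.

Thus $\mathcal M$ vanishes in some degree $l\ge1$. This means that for each word $J$ of length $l$ and each $j$ there is an identity over the free associative algebra,
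\[
Y_Je_j=\sum_{i,i'}F_{ii'}(Y)(Y_ie_{i'}+Y_{i'}e_i)+\sum_iF_i(Y)e_i .
\]
Here the $F_{ii'}$ are homogeneous of degree $l-1$. The $F_i$ are homogeneous of degree $l$ and lie in the ideal generated by the brackets of length $r+1$. Substitute $V_i$ for $Y_i$ and $\phi_j$ for $e_j$. A bracket of length $r+1$ of the $V_i$ is a combination of shorter brackets with smooth coefficients, so $F_i(V)$ is horizontal of order $l-1$. Therefore
\[
\|V_J\phi\|_{W^{3-l}}\lesssim\|\mathcal E\phi\|_{W^2}+\|\phi\|_{W^2}
\]
for $|J|=l$, and trivially also for $|J|<l$. The identity $f=G(f-Lf)$ and \eqref{eq:iso} give $\|f\|_{W^k}\lesssim\|f\|_{W^{k-1}}+\|\nabla f\|_{W^{k-1}}$ for all $k\in\mathbb Z$. Applying this $l$ times completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:info}}

By Lemma \ref{lem:Q} with $s=0$, the operator $A$ extends to a bounded map from $\X$ to $L^2(\pi)$, and $\langle h,h'\rangle_{LAN}=\langle\mathcal Qz_h,z_{h'}\rangle$ on $\X$. Write $\mathcal Qz_h=(\chi,\phi)$, where $\chi$ is paired with $h'$ and $\phi$ with $\dv h'$. Then
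\begin{equation}\label{eq:I}
Ih=\chi-\mathcal E\phi
\end{equation}
in the sense of distributions. In particular $I$ maps $\V$ into $\V$.

\emph{1. Regularity.} We show that if $h\in\X$ and $Ih=\psi$ is smooth, then $h$ is smooth. Let $z=z_h$, and put
\[
\mathcal D\phi=(\mathcal E\phi,\phi),\qquad K=(1-L)\mathcal J^{-1}(1-L^\dagger),\qquad T=\mathcal D^\dagger K\mathcal D .
\]
The operator $K$ is the inverse of $G^\dagger\mathcal JG$, and $T$ is horizontal of order six. By \eqref{eq:iso} and Lemma \ref{lem:korn}, for smooth $f$,
\[
\langle Tf,f\rangle\simeq\|(1-L^\dagger)\mathcal Df\|_{L^2}^2\simeq\|\mathcal Df\|_{W^2}^2\simeq\|f\|_{W^3}^2 .
\]
So $T:W^3\to W^{-3}$ is an isomorphism. By Lemma \ref{lem:spaces}, so is $T:W^3_s\to W^{-3}_s$ for every $s$. Since every distribution lies in some $W^3_{s'}$, the inclusion $Tf\in W^{-3}_s$ implies $f\in W^3_s$ for any distribution $f$.

Suppose that $z\in W^{-2}_s$, which is true for $s=0$. Equation \eqref{eq:I} says that $\mathcal Qz=\mathcal D\phi+(\psi,0)$. Applying $K$ gives
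\[
z=K\mathcal D\phi+z^*,\qquad z^*=K\big((\psi,0)-\mathcal Rz\big)\in W^{-2}_{s+\eps}.
\]
Moreover $\mathcal D^\dagger z=\mathcal E^\dagger h+\dv h=0$. Hence $T\phi=-\mathcal D^\dagger z^*\in W^{-3}_{s+\eps}$, so that $\phi\in W^3_{s+\eps}$, and therefore $z\in W^{-2}_{s+\eps}$. By induction $z$ is smooth.

\emph{2. The LAN norm.} We have $\langle\mathcal JGz,Gz\rangle\simeq\|z\|_{W^{-2}}^2$. Lemma \ref{lem:Q} with $s=-\eps/2$ therefore gives
\[
\|h\|_\X^2\lesssim\|h\|_{LAN}^2+\|z_h\|_{W^{-2}_{-\eps/2}}^2,\qquad h\in\X .
\]
The map $h\mapsto z_h\in W^{-2}_{-\eps/2}$ is compact on $\X$. So $A$ has closed range and a finite-dimensional kernel in $\X$. By Step 1 this kernel consists of smooth functions, so it equals $N$. The space $\X_0=\{h\in\X:\langle h,h'\rangle=0\text{ for all }h'\in N\}$ is a closed complement of $N$. Thus $A$ is bounded below on $\X_0$, which proves part 1.

\emph{3. The range.} Clearly $I$ has kernel $N$ and takes values in $N^\perp$. Conversely, let $\psi\in\V\cap N^\perp$. The Riesz representation theorem on $\X_0$ gives $h\in\X_0$ with $\langle h,h'\rangle_{LAN}=\langle\psi,h'\rangle$ for all $h'\in\X_0$. Both sides vanish for $h'\in N$, so $Ih=\psi$. By Step 1, $h\in\V$. \qed

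\section{Spectral analysis of $L_\theta$ and $(P_{t,\theta}:t\ge0)$}\label{sec:spec}

\subsection{Estimates for the semigroup and its kernel}

\begin{lem}\label{lem:forward}
\begin{enumerate}
\item For smooth $\theta$, the operators $P_t$ and $P_t^\dagger$ are bounded on every $H^s$, uniformly for bounded $t$, and they are smoothing for $t>0$.
\item There is $\nu$, depending only on $M$, with the following property. For each $R$, the map $\theta\mapsto p_\theta\in\F$ is bounded on $\{\theta:\|\theta\|_{H^\nu}\le R,\ a\ge R^{-1}\}$, and for $\theta$ and $\theta+h$ in this set,
\[
\|\dot p_h\|_\F+\|p_{\theta+h}-p_\theta\|_\F\lesssim\|h\|_{H^\nu},\qquad\|p_{\theta+h}-p_\theta-\dot p_h\|_\F\lesssim\|h\|_{H^\nu}^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta$ and $f$ be smooth. We have
\[
\langle Lf,f\rangle_{H^s}=-\langle a\nabla f,\Lambda^{2s}\nabla f\rangle-\langle a\nabla f,[\nabla,\Lambda^{2s}]f\rangle+\langle b\cdot\nabla f,f\rangle_{H^s}.
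\]
The first term equals $-\langle a\Lambda^s\nabla f,\Lambda^s\nabla f\rangle-\langle[\Lambda^s,a]\nabla f,\Lambda^s\nabla f\rangle$. The commutators $[\nabla,\Lambda^{2s}]$ and $[\Lambda^s,a]$ have orders $2s$ and $s-1$. Using $W^1_s\subset H^{s+\eps}$ in the second step, we get
\[
\langle Lf,f\rangle_{H^s}\le-c\|\nabla f\|_{H^s}^2+C\|\nabla f\|_{H^s}\|f\|_{H^s}\le-c'\|f\|_{H^{s+\eps}}^2+C'\|f\|_{H^s}^2 .
\]
By Gronwall's lemma, $P_t$ is bounded on $H^s$ and $\int_0^t\|P_{t'}f\|_{H^{s+\eps}}^2dt'\lesssim\|f\|_{H^s}^2$ for bounded $t$. Using the boundedness on $H^{s+\eps}$ as well, we find $\|P_tf\|_{H^{s+\eps}}\lesssim t^{-1/2}\|f\|_{H^s}$. Iteration and duality prove part 1.

Put $s_0=2d+5$. Choose $\nu>d/2+3$ so large that, for $|s|\le s_0+2$, the norm of multiplication by $g$ on $H^s$ and the norm of $[\Lambda^s,g]:H^{s-1}\to L^2$ are both $O(\|g\|_{H^\nu})$. For $|s|\le s_0$ the constants above are then uniform over the smooth elements of the given set. In particular $P_t:H^{-s_0}\to H^{s_0}$ is uniformly bounded for $t\in[\Delta/3,\Delta]$. Also $L_h:H^s\to H^{s-2}$ has norm $O(\|h\|_{H^\nu})$.

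Duhamel's formula reads
\[
P_{t,\theta+h}-P_{t,\theta}=\int_0^tP_{t',\theta+h}L_hP_{t-t',\theta}\,dt' .
\]
Applied once or twice, it writes each operator to be estimated as an integral of products with one or two factors $L_h$. Each product has at most three semigroup factors, whose times add up to $\Delta$. One of these times is at least $\Delta/3$. So the product maps $H^{-2d-1}$ to $H^{2d+1}$, with the required power of $\|h\|_{H^\nu}$. Since $\Lambda^{-d}$ is Hilbert--Schmidt, this operator norm dominates the $\F$-norm of the kernel.

General parameters are approximated in $H^\nu$ by smooth ones. The coefficients then converge in $C^3$, so the transition laws converge, and the estimates pass to the limit.
\end{proof}

From now on $\theta$ is smooth. Since the drift is horizontal, $L$ is associated with a sectorial form on $W^1$, and $P_t$ is an analytic semigroup on $L^2$. By smoothing, $t\mapsto p_t$ is real analytic on $(0,\infty)$ with values in each $C^k(M\times M)$.

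\begin{lem}\label{lem:jets}
Let $D$ be a differential operator, $x\in M$ and $t>0$. If $[Dp_t(\cdot,y)](x)=0$ for all $y$, then $Df(x)=0$ for all smooth $f$. The same holds with the two arguments of $p_t$ exchanged.
\end{lem}

\begin{proof}
The function $t'\mapsto DP_{t'}f(x)$ is analytic on $(0,\infty)$ and vanishes for $t'\ge t$. So it vanishes identically, and we let $t'\to0$. For the other argument, use $P^\dagger$.
\end{proof}

\subsection{Operators that commute with $P_\Delta$}

Differentiating the integrand of \eqref{eq:duhamel} in $t$ gives $[L,\dot P_h]=P_\Delta L_h-L_hP_\Delta$. Hence
\begin{equation}\label{eq:comm}
h\in N\quad\Longrightarrow\quad L_hP_\Delta=P_\Delta L_h .
\end{equation}
Let $\mathbf D$ be the list of the operators $V_iV_j+V_jV_i$, $i\le j$, and $V_i$. We can write $L_h=c\cdot\mathbf D$, and $h$ is smooth if and only if $c$ is. Let $\mathcal C_\Delta$ be the space of those $c\in L^2$ for which $c\cdot\mathbf D$ commutes with $P_\Delta$ on smooth functions. Let $\mathcal C_0$ be the space of smooth $c$ for which $c\cdot\mathbf D$ commutes with $L$. Then $\mathcal C_0\subset\mathcal C_\Delta$.

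\begin{lem}\label{lem:commutant}
The space $\mathcal C_\Delta$ has finite dimension and consists of smooth functions. It equals $\mathcal C_0$ for all $\Delta$ outside a closed discrete subset of $(0,\infty)$, which is empty if $L$ has real spectrum.
\end{lem}

\begin{proof}
$\mathcal C_\Delta$ is the kernel of the operator $T_\Delta:L^2(M)\to L^2(M\times M)$,
\[
T_\Delta c=c(x)\cdot\Lambda_y^{-3}\mathbf D_xp_\Delta-\Lambda_y^{-3}\mathbf D_y^\dagger\cdot\big(c(y)p_\Delta\big).
\]
By Lemma \ref{lem:jets}, the Gram matrix of the functions $\Lambda_y^{-3}\mathbf D_xp_\Delta(x,\cdot)$ is positive definite for each $x$. So the first term is bounded below. The second term takes values in $C^\infty(M_x;H^1(M_y))$ and is therefore compact. Thus $T_\Delta$ has closed range and a finite-dimensional kernel. If $T_\Delta c=0$, integrate in $y$ against $\Lambda_y^{-3}\mathbf D_xp_\Delta$. This shows that the Gram matrix times $c(x)$ is smooth, and so $c$ is smooth.

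Call $\Delta$ resonant if $\Delta(\lambda-\lambda')\in2\pi i\mathbb Z\setminus\{0\}$ for two eigenvalues $\lambda,\lambda'$ of $L$. There are at most countably many such lags, and none if the spectrum is real. If $\Delta$ is not resonant, then $P_\Delta$ and $L$ have the same generalised eigenspaces, and on each of them $L$ is a polynomial in $P_\Delta$. So for $c\in\mathcal C_\Delta$, the differential operator $[L,c\cdot\mathbf D]$ vanishes on all generalised eigenfunctions of $L$.

These functions span a dense subspace of $L^2$. Indeed, $L$ is a relatively compact perturbation of the self-adjoint operator $\dv(a\nabla\cdot)$, whose resolvent maps $L^2$ to $H^\eps$ and so lies in a Schatten class. For such operators completeness is Keldysh's theorem \cite[Theorem V.10.1]{GK}. By duality the formal adjoint of $[L,c\cdot\mathbf D]$ vanishes, so $c\in\mathcal C_0$.

Hence $T_\Delta^*T_\Delta$, restricted to $\mathcal C_0^\perp$, is an analytic family of self-adjoint Fredholm operators that is invertible at each non-resonant lag. By the analytic Fredholm theorem it is invertible outside a closed discrete set.
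\end{proof}

\subsection{The transition operator determines the second order part}

Write $\Gamma(f)=a\nabla f\cdot\nabla f$, which depends only on the operator $L$. For an equiregular frame, let $n_j$ be the dimension spanned by the brackets of length at most $j$. The homogeneous dimension is $Q=\sum_jj(n_j-n_{j-1})$, with $n_0=0$. In the next result the two frames may differ.

\begin{prop}\label{prop:gamma}
Let $L_0,L_1$ be generators with smooth parameters, built on equiregular frames with the same $Q$. If $e^{\Delta L_0}=e^{\Delta L_1}$, then $\Gamma_0=\Gamma_1$.
\end{prop}

\begin{proof}
Take $\Delta=1$ and $P=e^{L_0}=e^{L_1}$. Both processes have the invariant density $\mu$ of $P$, and we work in $L^2(\mu)$. There
\begin{equation}\label{eq:split}
L_i=-S_i+Z_i,
\end{equation}
where $S_i\ge0$ is self-adjoint with form $\int\Gamma_i(f)\,d\mu$, and $Z_i$ is a horizontal vector field. The invariance of $\mu$ makes $Z_i$ skew-symmetric, and $\|Z_if\|\lesssim\|S_i^{1/2}f\|$.

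Let $k^i_t$ be the kernel of $e^{-tS_i}$ with respect to $\mu$, and $\delta_i$ the Carnot--Carath\'eodory distance of the $i$-th frame. By \cite{NSW,JSC}, for $t\le1$ and $\varrho>0$,
\begin{equation}\label{eq:gauss}
\mu\{y:\delta_i(x,y)\le\varrho\}\lesssim\varrho^Q,\qquad k_t^i(x,y)\lesssim t^{-Q/2}\exp\big(-\delta_i(x,y)^2/(Ct)\big).
\end{equation}
For the trace inequalities used below we refer to \cite{Simon}.

\emph{1. The drift hardly changes the trace.} We drop the index $i$. In the Dyson series for $e^{tL}-e^{-tS}$, the $j$-th term is the integral of $e^{-t_0S}Ze^{-t_1S}\cdots Ze^{-t_jS}$ over $t_0+\dots+t_j=t$. We have $\|Ze^{-t_lS/2}\|\le Ct_l^{-1/2}$. Apply H\"older's inequality for Schatten norms, with exponents $t/t_l$, to the remaining factors $e^{-t_lS/2}$. This bounds the trace norm of the integrand by
\[
C^j(t_1\cdots t_j)^{-1/2}\tr e^{-tS/2}.
\]
The integral of $(t_1\cdots t_j)^{-1/2}$ is $(\pi t)^{j/2}/(j/2)!$. Summing over $j\ge1$ and using \eqref{eq:gauss}, we get
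\begin{equation}\label{eq:dyson}
|\tr e^{tL_i}-\tr e^{-tS_i}|\lesssim t^{(1-Q)/2},\qquad t\le1 .
\end{equation}

\emph{2. A convexity argument.} For an eigenvalue $\zeta\ne0$ of $P$, let $E_\zeta$ be the generalised eigenspace and $m_\zeta$ its dimension. This space consists of smooth functions and is invariant under $L_0$ and $L_1$. All eigenvalues of either operator on it have real part $\log|\zeta|$. By Lidskii's theorem,
\[
\tr e^{tL_i}\le\sum_\zeta m_\zeta|\zeta|^t .
\]
Apply the Gram--Schmidt process to bases of the spaces $E_\zeta$, one space after another. We obtain an orthonormal system $(f_j)$, divided into blocks $B_\zeta$, for which both $L_i$ are block triangular. So $\sum_{j\in B_\zeta}\langle L_if_j,f_j\rangle_\mu$ is the trace of $L_i$ on $E_\zeta$. Taking real parts,
\[
\sum_{j\in B_\zeta}\langle S_if_j,f_j\rangle_\mu=-m_\zeta\log|\zeta|,\qquad i=0,1 .
\]
The same identity holds for $S=(S_0+S_1)/2$, which is again a H\"ormander operator and so is essentially self-adjoint on $C^\infty$. Jensen's inequality, used twice, and the Golden--Thompson inequality give
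\[
\sum_\zeta m_\zeta|\zeta|^t\le\sum_je^{-t\langle Sf_j,f_j\rangle_\mu}\le\tr e^{-tS}\le\tr\big(e^{-tS_0/2}e^{-tS_1/2}\big).
\]
Expanding the Hilbert--Schmidt norm and using \eqref{eq:dyson}, we conclude that
\begin{equation}\label{eq:hs}
\|e^{-tS_0/2}-e^{-tS_1/2}\|_{HS}^2\le\sum_{i=0,1}\big(\tr e^{-tS_i}-\tr e^{tL_i}\big)\lesssim t^{(1-Q)/2}.
\end{equation}

\emph{3. Conclusion.} For smooth $f$ and $\chi$, a Taylor expansion of the semigroup at $t=0$ gives
\[
\frac1{2t}\iint\chi(x)\big(f(y)-f(x)\big)^2k_t^i(x,y)\,d\mu(x)\,d\mu(y)\to\int\chi\,\Gamma_i(f)\,d\mu .
\]
Fix an integer $l\ge1$ and let $O=\{\min(\delta_0,\delta_1)\le l\sqrt t\}$. By \eqref{eq:gauss} this set has measure $O(l^Qt^{Q/2})$, and $|f(y)-f(x)|\lesssim l\sqrt t$ on it. By \eqref{eq:hs} and the Cauchy--Schwarz inequality, the contributions of $O$ for $i=0$ and $i=1$ differ by $O(l^{2+Q/2}t^{1/4})$. By \eqref{eq:gauss}, the complement of $O$ contributes at most $C\sum_{j\ge l}j^{2+Q}e^{-j^2/C}$ to each integral. Let $t\to0$ and then $l\to\infty$.
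\end{proof}

\subsection{Proof of Theorem \ref{thm:id}}

\emph{Part 1.} Suppose that $\mathcal C_\Delta=\mathcal C_0$ and $h\in N$. By \eqref{eq:comm}, $L_h$ commutes with $L$. So $0=\dot P_h=\Delta L_hP_\Delta$, and $h=0$ by Lemma \ref{lem:jets}. The claim now follows from Lemma \ref{lem:commutant}.

\emph{Part 2.} Let $\mathfrak h$ be the space of smooth horizontal vector fields that commute with $P_\Delta$. It has finite dimension by Lemma \ref{lem:commutant}. We show that $\mathfrak h=\{0\}$ if $\theta$ is asymmetric.

Let $Z\in\mathfrak h$ have flow $\varphi_s$, and put $U_sf=f\circ\varphi_s$. Then $U_s$ commutes with $P_\Delta$, so $\varphi_s$ preserves $\mu$. The generator $U_sLU_{-s}$ is built on the transported frame and has the same transition operator as $L$. By Proposition \ref{prop:gamma}, $\varphi_s$ preserves $\Gamma$. It therefore preserves the span of the $V_i$, the metric $a^{-1}$ on that span, and the operator $S$ in the decomposition $L=-S+Z_L$ from \eqref{eq:split}.

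It follows that $\ad Z$ maps horizontal fields to horizontal fields, and that it is skew for the inner product $\int v\cdot a^{-1}v'\,d\mu$ of $v\cdot\nabla$ and $v'\cdot\nabla$. In particular $\mathfrak h$ is a Lie algebra. Also $[Z,Z_L]=[Z,L]$ is horizontal and commutes with $P_\Delta$, so it lies in $\mathfrak h$.

Write $Z_L=Y+Y'$, with $Y\in\mathfrak h$ and $Y'$ orthogonal to $\mathfrak h$. For $Z\in\mathfrak h$, the field $[Z,Y']$ lies in $\mathfrak h$. By skewness it is also orthogonal to $\mathfrak h$, so it vanishes. Hence
\begin{equation}\label{eq:inner}
[Z,L]=[Z,Y]\qquad\text{for all }Z\in\mathfrak h .
\end{equation}
Taking $Z=Y$ shows that $Y$ commutes with $L$, so $Y=0$ by asymmetry. Then every $Z\in\mathfrak h$ commutes with $L$, and $\mathfrak h=\{0\}$.

Now let $p_{\theta'}=p_\theta$. The operator $L_{\theta'}$ commutes with $P_{\Delta,\theta'}=P_\Delta$, so $\theta'$ is smooth by Lemma \ref{lem:commutant}. Proposition \ref{prop:gamma} gives $a'=a$. Thus $L_{\theta'}-L_\theta\in\mathfrak h$, and $\theta'=\theta$. In the drift model, \eqref{eq:comm} shows that $L_h\in\mathfrak h$ for every $h\in N$, so $N=\{0\}$.

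\emph{Part 3.} The derivation of \eqref{eq:inner} did not use asymmetry. The elements of $\mathfrak h$ generate isometries of a flat torus, so they are constant vector fields and $\mathfrak h$ is abelian. By \eqref{eq:inner} they commute with $L$. If $h\in N$, then $L_h\in\mathfrak h$, so $0=\dot P_h=\Delta L_hP_\Delta$, and $h=0$ by Lemma \ref{lem:jets}. \qed

\end{document}
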